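# A linear diameter bound for distance-regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a distance-regular graph of valency $k\ge3$ has diameter $O(k)$. This is the Bannai–Ito conjecture with the optimal order of growth. We also prove that the diameter is bounded by a polynomial in the smallest eigenvalue alone, and that the girth is $O(k^{5/6})$.

## 1. Introduction

Throughout, $\Gamma$ is a distance-regular graph with $n$ vertices, valency $k\ge3$, diameter $D\ge2$ and eigenvalues $k=\theta_0>\theta_1>\dots>\theta_D$. Its *columns* are the triples $(c_j,a_j,b_j)$, $1\le j<D$. A *run* is a maximal interval of indices with equal columns. The first run is the *head*, and its length is $h$. All implied constants are absolute.

### Previous results

Bannai and Ito [BI] conjectured that $D$ is bounded in terms of $k$. Ivanov [I] showed that $D\le4^kh$, and Bang, Dubickas, Koolen and Moulton [BDKM] proved the conjecture by bounding $h$. Chen [C] notes that their proof gives an exponential tower of height $O(k^2)$, and asks whether a polynomial or even a linear bound holds.

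The better bounds that are known either involve $h$ or need additional hypotheses; see [BHK], [C] and [DKT]. An example is Terwilliger's bound (F3) below for graphs with a quadrangle.

A stronger conjecture asks for a bound on $D$ in terms of $\theta_D$ alone [KCY, Conjecture 5.8]. It had been reduced to bounding the head of a geometric distance-regular graph in terms of $\theta_D$.

### New results

**Theorem 1.** There is an absolute constant $C$ such that $D\le Ck$.

The hypercubes show that this is optimal up to the value of $C$.

**Theorem 2.** We have $D=O(|\theta_D|^{13})$. Also $D=O(\alpha^{13})$, where $\alpha$ is the largest size of a coclique in the neighbourhood of a vertex. In particular, a distance-regular graph of order $(s,t)$ and valency at least three has diameter $O(t^{13})$, whatever the value of $s$.

**Theorem 3.** We have $h=O(k^{0.97})$, and the girth of $\Gamma$ is $O(k^{5/6})$.

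We have not optimised the constants or exponents. Whether the girth is bounded by an absolute constant remains open.

The main new idea is in Section 2. Inside a run, the distance matrices split into all-ones rectangles. Two consecutive distance matrices have no common kernel, so some rectangle is small. On the other hand, each side of a rectangle is the bottom layer of a subgraph with a large eigenvalue, which forces it to be large. Runs other than the head and its mirror image are therefore short on average. An arithmetic argument then bounds the head. The theorem of [BDKM] is not used.

### Standard facts

We use the following from [BCN, §4.1].

The $b_j$ are non-increasing, the $c_j$ are non-decreasing, and $c_i\le b_j$ if $i+j\le D$. The spheres $\Gamma_j(x)$ have size $k_j$, with $k_{j+1}=k_jb_j/c_{j+1}$. The distance matrices are $A_j=v_j(A)$, where $v_0=1$, $v_1=x$ and
$$xv_j=b_{j-1}v_{j-1}+a_jv_j+c_{j+1}v_{j+1}.$$
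The polynomials $u_j=v_j/k_j$ satisfy $xu_j=c_ju_{j-1}+a_ju_j+b_ju_{j+1}$.

The $\theta_i$ are the eigenvalues of the symmetric tridiagonal matrix $J$, indexed by $0,\dots,D$, with diagonal entries $a_j$ and off-diagonal entries $\sqrt{b_jc_{j+1}}$. The eigenvector for $\theta$ is $(\sqrt{k_j}\,u_j(\theta))_j$, and its squared norm is
$$M(\theta)=\sum_jk_ju_j(\theta)^2=n/\operatorname{mult}(\theta).$$
So $M(\theta)$ is rational and is constant on algebraic conjugates. For each eigenvalue $\theta$ there are unit vectors $\bar x$, one for each vertex $x$, with $\langle\bar x,\bar y\rangle=u_{d(x,y)}(\theta)$.

We also use four known theorems.

* **(F1)** (Ivanov [I]; see [BCN, §5.9].) A run starting at an index $p\ge2$ has length at most $p$. Moreover $D\le4^kh$.
* **(F2)** (Park, Koolen and Markowsky [PKM, §5, first lemma].) If $C\ge1/2$, $1\le j<D$ and $b_j\le Cc_j$, then $D\le8C^2j$ or $k\le2C$.
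* **(F3)** (Terwilliger; see [BCN, Corollary 5.2.2].) If $\Gamma$ has an induced quadrangle, then $D\le2k/(a_1+2)$.
* **(F4)** (Lenstra [L].) For a nonzero polynomial over $\mathbb Q$ with at most $r$ terms, the number of nonzero roots of degree at most $d$ over $\mathbb Q$ is bounded in terms of $r$ and $d$.

## 2. The run inequality

**Theorem 2.1.** Let $m\ge1$, and suppose that the columns $p,\dots,p+2m+1$ all equal $(c,a,b)$. Put
$$\theta=a+2\sqrt{bc}\,\cos\frac{\pi}{m+1},\qquad \beta=\max(1,b/c).$$
If $v_0(\theta),\dots,v_j(\theta)$ are positive, then $v_j(\theta)^2\le2m^4\beta^{m+1}k_p$.

*Proof.* **Step 1: a local identity.** Let $x\sim x'$ and $y\sim y'$, and suppose that all four distances between $\{x,x'\}$ and $\{y,y'\}$ lie in $[p,p+2m+1]$. We claim that
$$d(x,y)+d(x',y')=d(x,y')+d(x',y).\tag{2.1}$$
This is clear if the four distances are equal. Otherwise, by symmetry, assume $d(x,y)=l$ and $d(x,y')=l+1$. Then
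$$\Gamma_1(x)\cap\Gamma_{l-1}(y)\subseteq\Gamma_1(x)\cap\Gamma_l(y'),\qquad \Gamma_1(x)\cap\Gamma_{l+2}(y')\subseteq\Gamma_1(x)\cap\Gamma_{l+1}(y).$$
Both inclusions are equalities, since $c_l=c_{l+1}$ and $b_l=b_{l+1}$. Hence $d(x',y')=d(x',y)+1$, which proves (2.1). (This observation is classical and underlies Ivanov's bound.)

**Step 2: rectangles.** Let $i\in\{p+1,p+2\}$ and $d(x_0,y_0)=i$. Put $f(x)=d(x,y_0)-i$ and $g(y)=d(x_0,y)-i$. Let $X$ be the component of $x_0$ in the subgraph induced on $\{x:0\le f(x)<m\}$. Let $Y$ be the component of $y_0$ in the subgraph induced on $\{y:0\le g(y)<m\}$. Then
$$d(x,y)=i+f(x)+g(y)\qquad(x\in X,\ y\in Y).\tag{2.2}$$
To see this, induct along a path from $x_0$ in $X$ and a path from $y_0$ in $Y$. If three of the distances in (2.1) obey (2.2), then they lie in $[i,i+2m-2]$. The fourth then lies in $[i-1,i+2m-1]$, so (2.1) applies and gives (2.2) for it.

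Put $X_r=\{x\in X:f(x)=r\}$ and $Y_0=\{y\in Y:g(y)=0\}$. Let $X',Y'$ be the sets built in the same way from another pair in $X_0\times Y_0$. By (2.2), $X\subseteq X'$ and $Y\subseteq Y'$. Then $(x_0,y_0)\in X'_0\times Y'_0$, so the reverse inclusions hold too. Thus the rectangles $X_0\times Y_0$ partition the $nk_i$ ordered pairs at distance $i$. Their number is at least $\operatorname{rank}A_i$.

By the recurrence, $v_{p+1}$ and $v_{p+2}$ have no common zero. So $\ker A_{p+1}\cap\ker A_{p+2}=0$, and $\operatorname{rank}A_i\ge n/2$ for one of the two values of $i$. For this $i$, some rectangle has $|X_0||Y_0|\le2k_i$. Exchanging its sides if necessary,
$$|X_0|^2\le2k_i\le2\beta^2k_p.\tag{2.3}$$

**Step 3: the sides are large.** A vertex of $X_r$ has $a$ neighbours in $X_r$, has $b$ neighbours in $X_{r+1}$ if $r<m-1$, and has $c$ neighbours in $X_{r-1}$ if $r>0$. So $|X_r|=(b/c)^r|X_0|$. Define $\varphi=0$ outside $X$, and
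$$\varphi=(c/b)^{r/2}\,\frac{\sin((r+1)\pi/(m+1))}{\sin(\pi/(m+1))}\quad\text{on }X_r.$$
Then $\varphi\ge0$, $\varphi(x_0)=1$, and $A\varphi\ge\theta\varphi$ pointwise. Also $\sum_x\varphi(x)\le m^2\beta^{(m-1)/2}|X_0|$.

Put $S_l=(A_l\varphi)(x_0)$. Applying $A_l$ to $A\varphi\ge\theta\varphi$ gives
$$b_{l-1}S_{l-1}+a_lS_l+c_{l+1}S_{l+1}\ge\theta S_l.$$
So the numbers $W_l=S_{l+1}v_l(\theta)-S_lv_{l+1}(\theta)$ satisfy $W_0\ge0$ and $c_{l+1}W_l\ge b_{l-1}W_{l-1}$ for $1\le l<j$. Hence $S_l/v_l(\theta)$ is non-decreasing for $l\le j$, and
$$v_j(\theta)\le S_j\le m^2\beta^{(m-1)/2}|X_0|.$$
Now apply (2.3). ∎

To use Theorem 2.1 we need a lower bound on $v_j(\theta)$. For $1\le j<D$ put
$$\omega_j=\big|\sqrt{b_j}-\sqrt{c_j}\big|,\qquad R_j=a_j+2\sqrt{b_jc_j}=k-\omega_j^2.$$
We call $R_j$ the *value* of the index $j$ and of its run. Call $j$ *rising* if $b_j\ge c_j$, and *falling* otherwise. The rising indices come first. The values are non-decreasing on the rising indices and non-increasing on the falling ones.

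For $\theta\ge R_l$ define $\gamma_l\ge0$ by $\theta=a_l+2\sqrt{b_lc_l}\cosh\gamma_l$. Since $\cosh\gamma\le1+\gamma^2$ on $[0,1]$,
$$\gamma_l\ge\min\Big\{1,\sqrt{(\theta-R_l)/(2\sqrt{b_lc_l})}\Big\}.\tag{2.4}$$
The next lemma is a version of [BDKM, Proposition 8.2].

**Lemma 2.2.** Let $j$ be rising and $R_j\le\theta\le k$. For $1\le l\le j$ put $\rho_l=\sqrt{c_l/b_l}\,e^{\gamma_l}$. Then $\rho_l\ge(\theta-a_l)/(2b_l)$, and
$$u_l(\theta)\ge\rho_lu_{l-1}(\theta)>0,\qquad u_{l+1}(\theta)\ge\rho_lu_l(\theta).$$

*Proof.* The number $\rho_l$ is the larger solution of $F_l(\rho)=\theta$, where
$$F_l(\rho)=b_l\rho+a_l+c_l/\rho=k-b_l(1-\rho)+c_l(1/\rho-1).$$
This gives the first bound. The function $F_l$ increases on $[\sqrt{c_l/b_l},\infty)$ and $F_l(1)=k$, so $\rho_l\le1$. On $(0,1]$ we have $F_l\le F_{l+1}$, so $\rho_{l+1}\le\rho_l$ for $l<j$.

Now $u_1=F_1(\rho_1)/k\ge\rho_1$. If $u_l/u_{l-1}\ge\rho_l$, then $b_lu_{l+1}/u_l\ge\theta-a_l-c_l/\rho_l=b_l\rho_l$. Induction finishes the proof. ∎

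Since $k_j\ge\prod_{l=1}^jb_l/c_l$, the lemma gives $v_j(\theta)^2\ge k_j\exp(2\sum_{l\le j}\gamma_l)$. We obtain the form of Theorem 2.1 that we shall use.

**Corollary 2.3.** In Theorem 2.1 we have $0<R_p-\theta\le\pi^2\sqrt{bc}/m^2$. For every rising $j$ with $R_j\le\theta$,
$$2\sum_{l=1}^j\gamma_l\le\log(k_p/k_j)+(m+1)\log\beta+\log(2m^4).$$

## 3. The diameter is $O(h+k)$

**Proposition 3.1.** $D=O(h+k)$.

*Proof.* Let $I$ be the initial interval of indices $1\le j<D$ with $b_j\ge2c_j$. By (F2), or by (F1) when $k\le4$, it suffices to show that $|I|\le h+O(k)$.

If $j<l$ are rising indices with different columns, then $\omega_j-\omega_l\ge1/(2\sqrt{b_j})$. For $j,l\in I$ this gives
$$R_l-R_j\ge\omega_j/(2\sqrt{b_j})>1/7.\tag{3.1}$$
Define the non-decreasing function
$$G(x)=\sum_{l\in I}\sqrt{\max(x-R_l,0)/k}.$$

**Claim.** There is an absolute constant $K$ such that, if $m\ge7$ and a run in $I$ of value $R$ has length at least $2m+2$, then
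$$G(R-7k/m^2)\le K(k/m+\sqrt k).$$

We induct on the position of the run, for all $m$ at once. For the head, the left side is zero. Let the run start at $p\ge2$ and have column $(c,a,b)$. Put $m_*=\lceil12(bc)^{1/4}\rceil$ and $\mu=\min(m,m_*)$, and let $\theta$ be the number in Theorem 2.1 for the parameter $\mu$.

We have $(\mu+1)\log(b/c)=O(\sqrt k)$, because $(c/b)^{1/4}\log(b/c)$ is bounded. Apply Corollary 2.3 to the last $j\in I$ with $R_j\le\theta$. Using (2.4) and $2\sqrt{b_lc_l}\le k$, we get
$$2G(\theta)\le\sum_{l<p,\ R_l>\theta}\log(b_l/c_l)+O(\sqrt k).\tag{3.2}$$
If there is no such $j$, then $G(\theta)=0$ and (3.2) still holds.

*Case 1: $m\ge m_*$.* Here $\theta\ge R-1/14$. By (3.1), the sum in (3.2) is empty and $G(R)\le\sqrt2\,G(\theta)$. So $G(R)=O(\sqrt k)$.

*Case 2: $m<m_*$, and some earlier run of value $R'>\theta$ has length at least $4m+2$.* Since $\theta\ge R-5k/m^2$, we have $R'-7k/(2m)^2\ge R-7k/m^2$. The induction hypothesis for that run, with parameter $2m$, gives the claim with the same $K$.

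*Case 3: $m<m_*$, and there is no such run.* By (3.1), the sum in (3.2) involves $O(\sqrt{bc}/m^2)$ runs, so it has $O(\sqrt{bc}/m)$ terms. Each term has $c_l\ge c/4$, since otherwise
$$R-R_l\ge(\sqrt b-\sqrt c/2)^2-(\sqrt b-\sqrt c)^2\ge\sqrt{bc}/4>R-\theta.$$
The sum is therefore $O(\sqrt{kc}\,\log(4k/c)/m)=O(k/m)$. This proves the claim.

Now put $m_1=\lceil10\sqrt k\rceil$, and divide the runs in $I$ other than the head into three classes.

*Length at least $2m_1+2$.* Suppose the last such run starts at $p$ and has value $R$. By (3.1) and the claim,
$$(p-1)/\sqrt{14k}\le G(R-1/14)=O(\sqrt k).$$
So $p=O(k)$. By (F1), these runs have total length $O(k)$.

*Length in $[2m+2,4m+2)$, where $m=7\cdot2^i<m_1$.* Suppose there are $\nu$ such runs, the last of value $R$. By (3.1), at least $\lfloor\nu/2\rfloor$ of them have value at most $R-\nu/14$. If $\nu\ge200k/m^2$, then $\nu\ge2$ and
$$\frac\nu3\cdot2m\sqrt{\frac{\nu}{28k}}\le G(R-7k/m^2)=O(k/m).$$
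So in all cases $\nu=O(km^{-4/3})$. These runs have total length $O(km^{-1/3})$, and the sum over $i$ is $O(k)$.

*Length less than $16$.* By (3.1) there are $O(k)$ such runs.

Hence $|I|\le h+O(k)$. ∎

## 4. Arithmetic of a long head

If $c_2=1$, every edge lies in a unique maximal clique, called a *line*. Lines have $s+1$ vertices, where $s=a_1+1$, and each vertex is on $t+1\ge2$ lines. So $k=s(t+1)$, and $q:=b_1=st$ satisfies $q\ge\max(2,k/2)$.

**In Sections 4–6 we assume $h\ge2$**, so that $c_2=1$.

The *tail* is the possibly empty run with column $(q,a_1,1)$. Let $h^*$ be its length, and put $w=D-h-h^*\ge1$. A tail index $j$ has $c_j>b_j$, so $j>D/2$. Hence $h^*<D/2$ and $D<2h+2w$.

Call an index $j$ *inner* if $j-1,j,j+1$ all lie in the head or all lie in the tail. The number $e$ of other indices in $\{0,\dots,D\}$ is at most $w+5$. Put
$$\tilde J=(J-a_1\mathrm{Id})/\sqrt q,\qquad \xi(\theta)=(\theta-a_1)/\sqrt q.$$
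The inner rows of $\tilde J$ have entries $0$ and $1$. The principal submatrix on the inner indices is the adjacency matrix of two disjoint paths, with $h-2$ and $\max(h^*-2,0)$ vertices. A path with $r$ vertices has eigenvalues $2\cos(i\pi/(r+1))$, $1\le i\le r$. Interlacing gives:

$(*)$ In any interval, the numbers of eigenvalues of $\tilde J$ and of these paths differ by at most $e$. In particular, at most $2e$ eigenvalues have $|\xi|>2$.

The next lemma compares multiplicities at the edge and in the bulk of the spectrum, an idea due to Bannai and Ito.

**Lemma 4.1.** There is an absolute constant $\eta\in(0,1)$ with the following property. If $h\ge4000$ and $w+5\le h/20$, then for some $T$ the set $S$ of eigenvalues with $M(\theta)\le T$ has at least $h/4$ elements with $\xi\in[-2,2-\eta]$, and none with $\xi\in(2-\eta,2]$.

*Proof.* Put $P_j=q^{j/2}u_j(\theta)$. Then $P_{j-1}+P_{j+1}=\xi P_j$ for $1\le j\le h$. So
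$$Q=P_j^2-\xi P_jP_{j+1}+P_{j+1}^2$$
is independent of $j$ for $0\le j\le h$. Taking $j=0$ gives $Q=(1-\theta/k)(1+s\theta/k)$, that is,
$$\frac kqQ=\frac{q+1-\sqrt q\,\xi}{q}\cdot\frac{s+t+\sqrt q\,\xi}{t+1}.$$
Put $\kappa=(s+t)/(t+1)$. The right side is at most $6\kappa$ for $|\xi|\le2$, and at least $\kappa/12$ for $0\le\xi\le2$. Let
$$M_h(\theta)=\sum_{j=1}^hk_ju_j(\theta)^2=\frac kq\sum_{j=1}^hP_j^2,\qquad T=40000\,h\kappa.$$

*The bulk.* Orthogonality of the eigenvectors of $J$ gives $\sum_\theta M_h(\theta)/M(\theta)=h$. There are $D+1\le3h$ terms, each at most $1$. So at least $h/2$ eigenvalues have $M\le6M_h$.

By $(*)$, at most $0.06h+2e<h/4$ eigenvalues have $|\xi|>2\cos(\pi/100)$. All the others satisfy $P_j^2\le Q/(1-\xi^2/4)\le1100Q$. So at least $h/4$ eigenvalues have $|\xi|\le2$ and $M\le T$.

*The edge.* Let $N=4000$. Regard $\sum_{j=1}^NP_j^2-N^3Q/13$ as a quadratic form in the two initial values of a solution of $P_{j-1}+P_{j+1}=\xi P_j$.

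For $\xi=2$, the solutions are arithmetic progressions and $Q$ is the square of the common difference. The form is then positive definite, because $(N^3-N)/12>N^3/13$. By continuity it stays positive definite for $\xi\in[2-\eta,2]$, where $\eta$ is absolute.

For such $\xi$, cutting the head into blocks of length $N$ gives
$$M\ge M_h\ge\lfloor h/N\rfloor\,\frac{N^3}{13}\cdot\frac{\kappa}{12}>T.\qquad∎$$

The next result is a quantitative form of [BKM, Theorem 1.2].

**Proposition 4.2.** $h=O(w\log k)$.

*Proof.* We may assume the hypotheses of Lemma 4.1. Multiply the $e$ non-inner rows of $Y\,\mathrm{Id}-\tilde J$ by $\sqrt q$ and take the determinant. This shows that $q^{e/2}\prod_\theta(Y-\xi(\theta))$ has algebraic integer coefficients. By Gauss's lemma, so does its quotient by any monic factor. This applies to $q^{e/2}\prod_{\theta\in S}(Y-\xi(\theta))$.

With $N=|S|\le3h$, the discriminant of the last polynomial is
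$$q^{e(N-1)}\prod_{\{\theta,\theta'\}\subseteq S}\big(\xi(\theta)-\xi(\theta')\big)^2,$$
the product being over pairs of distinct elements. It is a positive algebraic integer. It is rational because $S$ is closed under conjugation. So it is at least $1$.

Let $N_0\ge h/4$ be the number of elements of $S$ with $\xi\in[-2,2-\eta]$, and put $\lambda=1-\eta/4$. The monic Chebyshev polynomial of degree $j$ for this interval is bounded on it by $2\lambda^j$. Write the Vandermonde determinant of the $N_0$ points in this basis. By Hadamard's inequality, its square is at most $(4N_0)^{N_0}\lambda^{N_0(N_0-1)}$.

By $(*)$, the set $S$ has at most $2e$ further elements, and all differences are at most $2k$. Therefore
$$1\le q^{eN}(2k)^{4eN}(4N_0)^{N_0}\lambda^{N_0(N_0-1)}.$$
Taking logarithms gives $h=O(\log h+e\log k)$, and the result follows. ∎

When $D-h$ is bounded, we can remove the dependence on $k$.

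**Proposition 4.3.** If $D\le h+r$, then $h$ is bounded in terms of $r$ alone.

*Proof.* Suppose $h$ is large in terms of $r$. Let $\chi$ be the characteristic polynomial of $J$, and let $\tilde\chi$ be that of $J$ with row and column $0$ deleted. The $(0,0)$ entry of the resolvent of $J$ is $\tilde\chi/\chi$, so $1/M(\theta)=\tilde\chi(\theta)/\chi'(\theta)$.

Substitute $x=a_1+z+q/z$. The block of $J$ on $l$ consecutive head indices has characteristic polynomial
$$U_l=\frac{z^{l+1}-(q/z)^{l+1}}{z-q/z}.$$
Expanding determinants shows that $\chi$ and $\tilde\chi$ are combinations of $U_h,U_{h-1},U_{h-2}$ with coefficients in $\mathbb Z[x]$ of degree at most $r+1$. Hence $\chi,\tilde\chi,\chi'$ have the respective forms
$$f_i(z)z^h+g_i(z)(q/z)^h\qquad(i=0,1,2),$$
where $f_i,g_i\in\mathbb Q(z)$ have degree $O(r)$.

Choose one value of $z$ for each eigenvalue. Discard the $O(r)$ eigenvalues for which $z$ is a pole of some $f_i$ or $g_i$, or a common zero of $f_0$ and $g_0$. For the others, $\chi(\theta)=0$ says that $(z^h,(q/z)^h)$ is proportional to $(g_0(z),-f_0(z))$. Therefore
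$$\frac1{M(\theta)}=\Psi(z),\qquad\text{where }\Psi=\frac{f_1g_0-g_1f_0}{f_2g_0-g_2f_0}.$$
The denominator is nonzero at $z$ because $\chi'(\theta)\ne0$.

By Lemma 4.1 and $(*)$, the number of eigenvalues in $S$ and the number with $\xi\in(2-\eta,2]$ both tend to infinity with $h$. So $\Psi$ is not constant. Since $M(\theta)$ is rational, each remaining $z$ has degree $O(r)$ over $\mathbb Q$.

There are at least $h-O(r)$ of these distinct nonzero numbers $z$. All are roots of $f_0z^h+g_0(q/z)^h$. After clearing denominators, this is a nonzero rational polynomial with $O(r)$ terms. Now (F4) bounds $h$. ∎

## 5. A bound on the second eigenvalue

The orthogonal vectors in the next proof are in the spirit of Terwilliger's tree bound [T].

**Lemma 5.1.** There are absolute constants $k_*,h_*$ with the following property. Let $k\ge k_*$ and $h\ge h_*$. Let $2\le L\le1.1h$, with $L<D$ and $L-1$ rising. Suppose that either

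1. $a_L\ge s+k^{0.81}$, or
2. $\min(b_L,c_L)\ge2s$ and $b_Lc_L\ge4k^{1.62}$.

Then $\theta_1<R_{L-1}+k^{0.82}$.

*Proof.* Suppose not. Write $u_j=u_j(\theta_1)$ and $\delta=1-\theta_1/k>0$. By Lemma 2.2, the numbers $u_0,\dots,u_L$ are positive and $u_L\ge(2k^{0.18})^{-L}$. From the identity
$$b_j(u_j-u_{j+1})=k\delta u_j+c_j(u_{j-1}-u_j)$$
we get, by induction,
$$u_j-u_{j+1}\ge\delta u_j\ge\delta u_L\qquad(0\le j\le L).\tag{5.1}$$
The unit vectors for $\theta_1$ satisfy $|\bar x-\bar y|^2=2\delta$ when $x\sim y$. Hence $|\bar x-\bar y|^2\le2\delta\,d(x,y)^2$ for all $x,y$.

Call a walk *reduced* if consecutive edges lie on different lines. A reduced walk of length at most $h$ is the unique geodesic between its ends. Indeed, if $x_0,\dots,x_j$ is a geodesic with $1\le j\le h$, then $c_j=1$, and the $s$ neighbours of $x_j$ outside $\Gamma_{j+1}(x_0)$ are exactly those on the line $x_{j-1}x_j$.

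Fix $o,y$ with $d(o,y)=L$. Let $r$ be the largest even integer with $2r+2\le h$, and put $Z=\Gamma_r(o)\cap\Gamma_L(y)$. In case 1, count the reduced walks from $o$ inside $\Gamma_L(y)$. In case 2, count those that alternate between $\Gamma_L(y)$ and $\Gamma_{L+1}(y)$. At most $s$ neighbours are forbidden at each step, so
$$|Z|\ge k^{0.81r}\ge k^{0.405h-3}.$$

The *children* of $z\in Z$ are its neighbours in $\Gamma_{r+1}(o)$. Its other neighbours form a clique of size $s$. Each $z\in Z$ has two children $z',z''$ at different distances from $y$. This is clear in case 2. In case 1, some child is at distance $L$ from $y$. Some other child is not, because a clique cannot meet both $\Gamma_{L-1}(y)$ and $\Gamma_{L+1}(y)$.

Put $e_z=\bar z'-\bar z''$. Then $|e_z|^2\le8\delta$ and $e_z\perp\bar o$. By (5.1), $|\langle e_z,\bar y\rangle|\ge\delta u_L$.

The vectors $e_z$ are pairwise orthogonal. To see this, join distinct $z_1,z_2\in Z$ through their last common ancestor, cutting the corner if the two edges there lie on one line. This walk is reduced, and it stays reduced when a child is added at each end. So every child of $z_1$ is at distance $d(z_1,z_2)+2$ from every child of $z_2$.

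Bessel's inequality for $\bar y-\bar o$ now gives $|Z|\,\delta u_L^2/8\le2\delta L^2$. Hence
$$k^{0.405h-3}\le16(1.1h)^2\,2^{2.2h}\,k^{0.396h}.$$
This is false when $k$ and $h$ are both large. ∎

## 6. Bounding the head

**Proposition 6.1.** $h=O\big((k^{0.82}+\sqrt{ks})\log^2k\big)$.

*Proof.* Put $\Lambda=\max(k_*,6)\,(k^{0.82}+\sqrt{ks})$. Then $R_1\le\Lambda=O(k)$. Suppose $h\ge K\Lambda\log^2k$, where $K$ is a large absolute constant. The implied constants below do not depend on $K$. We shall prove that $w=O(\Lambda\log k)$. For large $K$, this contradicts Proposition 4.2.

A *middle* run is a run other than the head and the tail. Number the rising middle runs $1,2,\dots$ starting from the head. Number the falling middle runs $1,2,\dots$ starting from the far end.

Every column has $1\le b,c\le q$. On either side, $\omega$ changes by at least $1/(2\sqrt k)$ between distinct columns. So the $\nu$-th middle run on either side has $\omega\le\omega_1-\nu/(2\sqrt k)$. Since $\omega_1=\sqrt q-1\ge\sqrt k/5$, its value $R$ satisfies
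$$\Delta:=R-R_1=\omega_1^2-\omega^2\ge\nu/10.$$

Call a middle run *low* if $R\le6\Lambda$. For a low run put
$$m=\big\lceil\pi\sqrt{6\Lambda/\Delta}\,\big\rceil=O\big(\sqrt{\Lambda/\Delta}\big)=O\big(\sqrt{\Lambda/\nu}\big).$$
Call a low run *long* if its length is at least $2m+2$, and *short* otherwise. The short runs among the first $\nu$ middle runs on one side have total length $O(\sqrt{\Lambda\nu})$. Low runs have $\nu\le60\Lambda$, so all short runs together have length $O(\Lambda)$.

Suppose that $p,\dots,p+2m+1$ lie in a long run. The number $\theta$ of Corollary 2.3 is at least $R_1+\Delta/2$, because $2\sqrt{bc}\le6\Lambda$. By (2.4), $\gamma_l\ge1/m$ for every head index $l$. Corollary 2.3 with $j=h$ gives
$$2h/m\le\log(k_p/k_h)+O(m\log k).$$
Since $m^2=O(\Lambda)$ and $K$ is large,
$$\log(k_p/k_h)\ge h/m.\tag{6.1}$$

**Step 1: there is no long rising run.** Suppose the first one is the $\nu$-th middle run and starts at $p$. The earlier middle runs are short, so
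$$p-h=O(\sqrt{\Lambda\nu})=O(\sqrt{\Lambda\Delta})=O(\Lambda/m).$$
Since $k_p/k_h\le k^{p-h}$, inequality (6.1) gives $h=O(\Lambda\log k)$. This is a contradiction.

**Step 2: at most three indices have $R_j>6\Lambda$.** Suppose there is such an index, so that $k>\Lambda\ge k_*$. Let $L$ be the first index with $R_L>\Lambda$. All earlier indices are rising, so Step 1 gives $L\le h+O(\Lambda)\le1.1h$.

Either $a_L>\Lambda/3$ or $\sqrt{b_Lc_L}>\Lambda/3$. These imply conditions 1 and 2 of Lemma 5.1, respectively. Hence $\theta_1<2\Lambda$.

If $R_j>6\Lambda$, the block of $J$ on $\{j,j+1\}$ has an entry greater than $2\Lambda$, and so has an eigenvalue greater than $\theta_1$. By interlacing, no two such indices can differ by $3$ or more. This proves Step 2.

By Steps 1 and 2 there are $O(\Lambda)$ rising middle indices. Also $k_{j+1}\le k_j$ for falling $j$. Therefore
$$\log(k_j/k_h)\le O(\Lambda\log k)\quad\text{for all }j.\tag{6.2}$$

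**Step 3: the long falling runs have total length $O(\Lambda\log k)$.** For such a run, (6.1) and (6.2) give $1/m=O(1/K)$. So $\Delta=O(k/K^2)$, and $\omega^2=\omega_1^2-\Delta\ge k/36$ for large $K$. Hence $b/c\le25/36$, and $k_{j+1}\le\frac{25}{36}k_j$ for every index $j$ of the run.

Apply (6.1) to the last $2m+2$ indices of the last long run. It gives $k_p\ge k_h$. By (6.2), only $O(\Lambda\log k)$ indices of long runs can precede $p$. Since $m=O(\sqrt\Lambda)$, Step 3 follows.

Adding the contributions gives $w=O(\Lambda\log k)$, as required. ∎

## 7. Large lines

In this section $c_2=1$, $s>t$ and $D\ge h+2$. We allow $h=1$.

We first recall some standard geometry. Let $N$ be the vertex–line incidence matrix, so that $NN^{\mathsf T}=A+(t+1)\mathrm{Id}$. There are $n(t+1)/(s+1)<n$ lines. Hence
$$\theta_D=-t-1,\qquad M(\theta_D)\le\frac{s+1}{s-t}.\tag{7.1}$$

The eigenvector $x\mapsto u_{d(x,y)}(\theta_D)$ sums to zero on every line, and consecutive $u_j$ do not both vanish. It follows that, for $j<D$, every line at distance $j$ from a vertex $y$ has the same number $\psi_j\in[1,s]$ of vertices nearest to $y$. Moreover
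$$u_{j+1}(\theta_D)/u_j(\theta_D)=-\psi_j/(s+1-\psi_j).$$
If $d(x,y)=j$, let $\tau_j$ be the number of lines through $x$ at distance $j-1$ from $y$. Then
$$c_j=\tau_j\psi_{j-1},\qquad b_j=(t+1-\tau_j)(s+1-\psi_j).$$
Moving $y$ along a geodesic shows that $\psi_j$ and $\tau_j$ are non-decreasing. Both equal $1$ on the head. So one of the following holds:

* **(A)** $c_{h+1}=\tau_{h+1}\ge2$;
* **(B)** $c_{h+1}=1$ and $\psi_{h+1}\ge2$.

In case (B) we need one more fact.

$(**)$ If a line $\ell$ is at distance $h+1$ from $y$, then the geodesics from $y$ to the nearest vertices of $\ell$ start on distinct lines.

Indeed, suppose the geodesics to $x_1\ne x_2$ have second vertices $y_1,y_2$ on one line through $y$. Since $\psi_h=1$, we have $y_1\ne y_2$ and $d(x_1,y_2)=h+1$. There are then two geodesics from $x_1$ to $y_2$, one through $y_1$ and one through $x_2$. This contradicts $c_{h+1}=1$.

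The lines in $(**)$ are all at distance $h+1$ from any vertex of $\ell\cap\Gamma_{h+2}(y)$. So in case (B),
$$2\le\psi_{h+1}\le\tau_{h+2}\le t+1.\tag{7.2}$$

The next lemma is a weak form of a known bound; see [DKT, Corollary 7.7] and [KCY, Proposition 5.10]. We include a proof.

**Lemma 7.1.** $D=O(th)$.

*Proof.* *Case (A).* Take $x,x^+,y$ with $d(y,x)=j$, $d(x,x^+)=h$ and $d(y,x^+)=j+h$. Let $U$ be the set of neighbours of $x$ off the first line of the geodesic from $x$ to $x^+$. Let $U^+$ be the set of neighbours of $x^+$ off its last line.

Being at distance $h$ defines a $(c_{h+1}-1)$-regular bipartite graph between $U$ and $U^+$, which has a perfect matching. Summing $d(y,z^+)\le d(y,z)+h$ over the matched pairs gives
$$b_{j+h}-c_{j+h}+\psi_{j+h-1}\le b_j-c_j-(s+1-\psi_j).$$
So $b_j-c_j$ drops by at least $s+1$ every $h$ steps. Its total drop is at most $2s(t+1)$.

*Case (B).* Take $d(y,x)=j$, $d(x,x^+)=h+1$ and $d(y,x^+)=j+h+1$, and define $U,U^+$ as before. Consider the pairs $(z,z^+)\in U\times U^+$ at distance $h$. By $(**)$, each of the $t$ lines through $x$ that meet $U$ occurs in exactly $\psi_{h+1}-1$ pairs. The same holds at $x^+$.

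If the line $xz$ is at distance $j-1$ from $y$, then the line $x^+z^+$ is at distance $j+h$ from $y$. So is the last line of the geodesic. Hence $\tau_{j+h+1}\ge\tau_j+1$. Since every $\tau_j\le t+1$, the lemma follows. ∎

**Proposition 7.2.** Every $\Gamma$ with $c_2=1$ and $k\ge(t+1)^{13}$ has $h=O(1)$.

*Proof.* Here $t+1\le k^{1/13}$ and $s\ge k^{12/13}>t$. We may assume that $h$ is large. By Proposition 6.1, $k$ is then large too. By Proposition 4.3, it suffices to prove that $D\le h+204$. Assume $D\ge h+5$.

Put $L=h+1$ in case (A) and $L=h+2$ in case (B). Using (7.2), we have $\tau_L\ge2$, $c_{L-1}=1$ and $\psi_{L-1}\le t+1$. So
$$R_{L-1}\le s+t^2+2\sqrt k,\qquad a_L\ge\tau_L(s-\psi_{L-1})\ge2(s-t-1).$$
Lemma 5.1 gives $\theta_1<s+2k^{0.82}<a_L$.

Let $L+2\le j<D$. Since $a_L>\theta_1$, interlacing shows that the block of $J$ on $\{j,j+1\}$ has spectral radius at most $\theta_1$. This is also the spectral radius of the subgraph $H$ induced on $\Gamma_j(y)\cup\Gamma_{j+1}(y)$.

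Let $B$ be the incidence matrix between the vertices of $H$ and the lines at distance $j$ from $y$. Entrywise, $BB^{\mathsf T}\le A_H+(t+1)\mathrm{Id}$. The matrix $B^{\mathsf T}B$ has constant row sum
$$\psi_j(t+1-\tau_j)+(s+1-\psi_j)\tau_{j+1}\ge(s+1)+(s+1-\psi_j).$$
Comparing spectral radii gives
$$s+1-\psi_j\le\theta_1+t-s\le3k^{0.82}\qquad(L+2\le j<D).\tag{7.3}$$

Put $T_j=k_ju_j(\theta_D)^2$. Then
$$\frac{T_{j+1}}{T_j}=\frac{(t+1-\tau_j)\,\psi_j}{\tau_{j+1}\,(s+1-\psi_j)}.$$
This ratio is always at least $1/k$. For $j\ge L+2$, (7.3) shows that it is at least $k^{11/13-0.82}/6\ge k^{0.02}$. Hence
$$T_D\ge T_h\,k^{-4+0.02(D-L-2)}.$$

On the other hand, $T_0=1$ and $T_j=\frac{t+1}t(t/s)^j$ for $1\le j\le h$. Also
$$1+\sum_{j=1}^\infty\frac{t+1}t\Big(\frac ts\Big)^j=\frac{s+1}{s-t}.$$
So (7.1) gives $\sum_{j>h}T_j\le T_h\,t/(s-t)\le T_h$. Therefore $D\le L+202\le h+204$. ∎

## 8. Proofs of the main theorems

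**Proof of Theorem 3.** For the bound on $h$ we may assume $h\ge2$. If $k\ge(t+1)^{13}$, then $h=O(1)$ by Proposition 7.2. Otherwise $s<k^{12/13}$, and Proposition 6.1 gives
$$h=O(k^{25/26}\log^2k)=O(k^{0.97}).$$

If the girth exceeds $3$, then $a_1=0$, and either $c_{h+1}\ge2$ or $a_{h+1}>0$. So the girth is at most $2h+3$. Proposition 6.1 with $s=1$ gives $h=O(k^{0.82}\log^2k)=O(k^{5/6})$. ∎

**Proof of Theorem 1.** Combine Proposition 3.1 and Theorem 3. ∎

**Proof of Theorem 2.** The graph contains an induced $K_{1,\alpha}$, so $2\le\alpha\le\theta_D^2$. Local graphs are $a_1$-regular, so $k\le\alpha(a_1+1)$.

*Suppose $c_2=1$.* Then $\alpha=t+1$. If $s\le t$, then $k\le\alpha^2$, and Theorem 1 gives both bounds.

If $s>t$, then $|\theta_D|=\alpha$, as in (7.1). For $k<\alpha^{13}$ we again use Theorem 1. For $k\ge\alpha^{13}$, Proposition 7.2 gives $h=O(1)$. Then $D=O(\alpha)$, either because $D\le h+1$ or by Lemma 7.1.

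*Suppose $c_2\ge2$.* We show that $D=O(\alpha^6)$, which gives both bounds. By (F3), we may assume that there is no induced quadrangle. We claim that
$$a_1+1\le2\alpha^2c_2.\tag{8.1}$$

Work in a local graph that contains a coclique $z_1,\dots,z_\alpha$. In this local graph, the common neighbours of two non-adjacent vertices form a clique of size $c_2-1\ge1$.

Let $K_i$ consist of $z_i$ and the vertices adjacent to $z_i$ but to no other $z_j$. It is a clique, since $\alpha$ is maximum. The set $Z$ of remaining vertices is a union of $\binom\alpha2$ cliques of size $c_2-1$. Thus $|Z|\le\alpha^2c_2/2$ and $|K_i|\ge a_1+1-|Z|$. The local graph is covered by at most $\alpha^2$ cliques. If some $|K_i|<\alpha^2c_2$, then (8.1) holds, so assume otherwise.

Call a vertex outside $K_i$ *partial* to $K_i$ if it is not adjacent to all of $K_i$. Such a vertex has fewer than $c_2$ neighbours in $K_i$. Within one clique of the cover, the partial vertices have nested neighbourhoods in $K_i$, because there is no induced quadrangle. So fewer than $\alpha^2c_2$ vertices of $K_i$ have a partial neighbour. Choose $x_i\in K_i$ with no neighbour partial to $K_i$.

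Every vertex of $K_1$ is partial to $K_2$, and conversely. So $x_1$ and $x_2$ are non-adjacent. They have a common neighbour, which must lie outside $K_1\cup K_2$ and be adjacent to all of $K_1\cup K_2$. Hence $a_1\ge2(a_1+1-|Z|)$, which proves (8.1).

By (8.1), $b_2\le k\le2\alpha^3c_2$. If $D\ge3$, then (F2) gives $D\le64\alpha^6$ or $k\le4\alpha^3$. In the latter case Theorem 1 applies.

Finally, a graph of order $(s,t)$ is locally a disjoint union of $t+1$ cliques of size $s$, so it has $\alpha=t+1$. ∎
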